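\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cone}{cone}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\renewcommand{\P}{\mathbb P}
\newcommand{\reg}{\mathcal O}
\newcommand{\W}{\mathcal W}
\newcommand{\sym}{\mathfrak S}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
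\title[Faithful K\"ahler monodromy for Hilbert schemes]{Faithful K\"ahler monodromy for Hilbert schemes and generalised Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\ge2$ the fundamental group of the stringy K\"ahler moduli space of the Hilbert--Chow morphism acts faithfully on the derived category of the Hilbert scheme of $n$ points on any smooth projective surface. This group is free, with one generator for each fraction in $(0,1]$ of denominator at most $n$. It also acts faithfully on the derived category of the generalised Kummer variety of dimension $2n-2$. The proof deforms the ADHM potential until the monodromy becomes an action of braids by spherical twists.
\end{abstract}
\maketitle

\section{Introduction}
Let $X$ be a smooth projective surface over $\C$ and $n\ge2$. The Hilbert--Chow morphism $X^{[n]}\to S^nX$ is a crepant resolution, and by \cite{BKR} and \cite{Hai} it gives rise to an equivalence
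\[\D^b(X^{[n]})\simeq\D^b_{\sym_n}(X^n)\,.\]
Autoequivalences of this category can be induced from the surface \cite{Plo}, and K3 and abelian surfaces provide further ones through universal sheaves \cite{Add,Mea}. We are interested in those which are present on every surface because they come from the resolution itself. Our starting points are the following results.
\begin{itemize}
\item Krug showed in \cite{Kr1} that the small diagonal defines a $\P^{n-1}$-functor. Its twist adds a direct factor $\Z$ to the group of standard autoequivalences coming from $X$. In \cite{Kr2} he found about $n/2$ such twists. Relations between two twists along $\P$-objects are studied in \cite{HK}.
\item Up to a sign in the variable, the quantum differential equation of $(\A^2)^{[n]}$ is a regular connection on
\[M_n:=\C^*\setminus\{\text{roots of unity of order }2,\dots,n\}\,,\]
see \cite{OP}. This curve is the \textit{stringy K\"ahler moduli space}. The programme of Bezrukavnikov and Okounkov lifts such monodromy to derived categories (compare \cite{ABM}).
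\item Halpern-Leistner and Sam \cite{HLS} constructed actions of this kind for a large class of GIT quotients. In particular, $\pi_1(M_n\setminus\{1\})$ acts on $\D^b((\A^2)^{[n]})$. They ask in \cite[Remark 6.8]{HLS} when their actions are faithful.
\end{itemize}
Faithfulness theorems are available for Kleinian singularities \cite{ST,IUU,BT}, which includes our local problem for $n=2$, for their deformations in type A \cite{DS}, and for threefold flops \cite{HW}. To our knowledge, none was known for the monodromy on the Hilbert scheme of a fixed number $n\ge3$ of points. We prove one for all $n$.

\begin{theorem}\label{main}
For every $n\ge2$ and every smooth projective surface $X$, the autoequivalences of Halpern-Leistner and Sam glue to an injective homomorphism
\[\pi_1(M_n)\hookrightarrow\Aut(\D^b(X^{[n]}))\,.\]
Together with the shifts and the standard autoequivalences coming from $X$, its image generates the direct product $\pi_1(M_n)\times\Z\times(\Aut(X)\ltimes\Pic(X))$.
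\end{theorem}

The group $\pi_1(M_n)$ is free of rank $\varphi(1)+\dots+\varphi(n)\sim3n^2/\pi^2$, where $\varphi$ is Euler's function. We regard it as a subgroup of $\pi_1(M_n\setminus\{1\})$ by means of the standard generators, see section \ref{windows}.

The heart of the matter is local. Let $H\subset(\A^2)^{[n]}$ and $S\subset S^n\A^2$ be the loci with centre of mass $0$, let $\mu\colon H\to S$ be the Hilbert--Chow morphism, and let $\rho$ be the action of \cite{HLS} on $\D^b(H)$.

\begin{theorem}\label{local}
Let $\gamma\in\pi_1(M_n\setminus\{1\})$. If $\rho(\gamma)$ maps every object supported on $\mu^{-1}(0)$ to a shift of itself, then $\gamma$ is trivial in $\pi_1(M_n)$.
\end{theorem}

In section \ref{windows} we recall the construction of $\rho$ by matrix factorisations. A loop $\kappa(t)$ in $M_n\setminus\{1\}$ defines the braid $(1,\kappa(t),\dots,\kappa(t)^n)$, and we show in section \ref{braids} that this braid, taken modulo the centre, determines the class of the loop in $\pi_1(M_n)$. In section \ref{cyclic} we detect the braid by the growth of matrix factorisations on a cyclic quiver. The main new step is in section \ref{deform}: the cyclic quiver occurs in a deformation of the ADHM potential, so semicontinuity carries the growth back to $H$. In section \ref{global} we pass to arbitrary surfaces, and in the last section to generalised Kummer varieties. We do not determine the full group of autoequivalences. Neither do we prove that Krug's twists lie in the image of $\pi_1(M_n)$, although we expect this.

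\section{Window equivalences}\label{windows}
Let $G$ be $\GL_n$ or its diagonal torus $\T$, with weight lattice $\Z^n=\bigoplus\Z e_k$. We consider representations $Z$ of $G$ whose non-zero weights, after removing one copy of each root of $G$, form pairs $\pm\beta_1,\dots,\pm\beta_r$. The $\beta_i$ will always span $\R^n$ and be of the form $e_k$ or $e_k-e_l$. We set
\[\nabla:=\sum_i\,[-\beta_i/2,\beta_i/2]\subset\R^n\,.\]
Each facet of $\nabla$ is orthogonal to some $\sum_{k\in I}e_k$, so the character $\det$ is parallel to no facet. Let $Z^+$ and $Z^-$ be the semistable loci of $\det$ and its inverse. In our examples $Z$ is a space of framed quiver representations and $G$ acts freely on $Z^\pm$. We choose the signs so that $Z^+$ consists of the representations generated by the framing. A Weyl-invariant $\delta\in\R^n$ is \textit{generic} if the boundary of $\delta+\nabla$ contains no lattice point.

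\begin{theorem}[{\cite[Theorem 3.2]{HLS}}]
For generic $\delta$, let $\mathcal E_\delta$ be the sum of the bundles $\reg_Z\otimes M$, where $M$ runs through the irreducible representations with weights in $\delta+\nabla$. Then $\mathcal E_\delta$ descends to a tilting generator of $\D^b(Z^\pm/G)$ with the same endomorphism algebra $\Lambda_\delta$.
\end{theorem}

Let $W\ne0$ be an invariant function with $W(0)=0$. The \textit{window} $\W_\delta$ is the homotopy category of equivariant matrix factorisations of $W$ on $Z$ whose terms are summands of finite sums of $\mathcal E_\delta$. On a smooth variety we write $\MF(-,W)$ for the derived category of factorisations. By \cite{Orl} it is the quotient of $\D^b(W^{-1}(0))$ by the perfect complexes, and it only depends on a neighbourhood of the critical locus. If an additional $\C^*$ acts with $W$ of weight one, both categories have graded versions. The following consequence is standard (see \cite{Seg} and \cite[section 5]{HLS}).

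\begin{cor}\label{res}
The restrictions $\W_\delta\to\MF(Z^\pm/G,W)$ are equivalences, in the graded as well as in the ungraded case. This remains true if $Z$ is replaced by a subvariety $Q$ cut out by a regular sequence of invariant functions, provided that $Q^\pm/G$ is smooth and $W|_Q\ne0$.
\end{cor}
\begin{proof}
By the Koszul resolution, the tilting generator restricts to a tilting generator on the zero scheme of a regular sequence of invariants, and its endomorphism algebra is the corresponding quotient of $\Lambda_\delta$. Let $\Lambda$ be the algebra belonging to $Z$ or $Q$. Then $\MF$ is the singularity category of $\Lambda/W$. Since $\Lambda$ has finite global dimension, this is the homotopy category of factorisations of $W$ by projective $\Lambda$-modules \cite{Buch}.
\end{proof}

By a \textit{path} $\gamma$ we mean a sequence $\delta_0,\dots,\delta_m$ of generic parameters together with a sign $\eps_i$ for each step. Its \textit{transport} $\tau_\gamma$ is the composition of the equivalences
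\[\W_{\delta_{i-1}}\xrightarrow{\simeq}\MF(Z^{\eps_i}/G,W)\xleftarrow{\simeq}\W_{\delta_i}\,.\]
It is immediate that a functor commutes with transport if it maps windows to windows and descends to the two semistable quotients. We will use this repeatedly. It applies in particular to forgetting the grading.

The fibre of a factorisation $P$ at $0\in Z$ is a two-periodic complex of vector spaces. Let $r(P)$ be the dimension of its cohomology. For a closed path $\gamma$ we call $P\in\W_{\delta_0}$, or the corresponding object of $\MF(Z^+/G,W)$, \textit{$\gamma$-bounded} if
\[\sup_{N\ge0}\ r(\tau_\gamma^NP)<\infty\,.\]

\begin{lemma}\label{bounded}
The $\gamma$-bounded objects form a thick subcategory. If $f=(f_1,\dots,f_m)$ are invariant functions vanishing at $0$, with Koszul complex $\Kos(f)$, then $P$ is $\gamma$-bounded if and only if $P\otimes\Kos(f)$ is.
\end{lemma}
\begin{proof}
The function $r$ is invariant under shifts, additive on direct sums and subadditive on triangles. Tensoring by $\Kos(f)$ commutes with transport and multiplies $r$ by $2^m$.
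\end{proof}

We now specialise to $G=\GL_n$ and
\[V=\mathfrak{sl}_n\oplus\mathfrak{sl}_n\oplus\mathfrak{gl}_n\oplus\C^n\oplus(\C^n)^\vee\ni(x,y,z,u,v)\quad,\quad W=\tr\bigl(z([x,y]+uv)\bigr)\,,\]
with $\C^*$ scaling $z$. At a critical point in $V^+$ the matrix $z$ commutes with $x$ and $y$ and kills $u$, hence vanishes. Thus \cite{Isi,Shi} and the ADHM description of $H$ identify the graded category $\MF(V^+/G,W)$ with $\D^b(H)$. This identification is linear over the functions $\tr(x^ay^b)$, which generate $\C[S]$.

Set $\Sigma:=\{a/b\mid a\in\Z,\ 1\le b\le n\}$. For $|I|=b$, the functional $\sum_{k\in I}e_k$ has the maximum $b(n-b)+b/2$ on $\nabla$. Hence
\[\delta(s):=(s-\tfrac12,\dots,s-\tfrac12)\]
is generic for $s\in\R\setminus\Sigma$. A curve in $\C\setminus\Sigma$ with real end points is homotopic to a chain of arcs in the upper and lower half-planes. Giving them the signs $+$ and $-$ we obtain a path, whose transport only depends on the homotopy class by van Kampen's theorem. Tensoring by $\det$ identifies the windows at $s$ and $s+1$, and $\kappa=e^{2\pi is}$ identifies $(\C\setminus\Sigma)/\Z$ with $M_n\setminus\{1\}$. The result is the action
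\[\rho\colon\pi_1(M_n\setminus\{1\})\to\Aut(\D^b(H))\]
of \cite[Corollary 6.12]{HLS}.

Fix a base point $s_0\in(0,1/n)$. Consider the arc from $s_0$ to $s_0+1$ in the upper half-plane and, for each $w\in\Sigma\cap(0,1)$, the loop which approaches $w$ through the upper half-plane, encircles it and returns. These generate a subgroup of $\pi_1(M_n\setminus\{1\})$ that maps isomorphically to $\pi_1(M_n)$. We identify the two groups.

\section{The K\"ahler moduli space and braids}\label{braids}
Let $C_n$ be the space of tuples $(\zeta_0,\dots,\zeta_n)$ of distinct complex numbers modulo affine transformations. Its fundamental group is the pure braid group on $n+1$ strands modulo its centre. Forgetting a point gives a fibre bundle $C_n\to C_{n-1}$ whose fibre is a punctured plane. So $C_n$ is aspherical and $\pi_1(C_n)$ is torsion-free. The universal cover is a Teichm\"uller space, in which any two points are joined by a unique geodesic (see \cite{FM}). There is the injective map
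\[f_n\colon M_n\to C_n\quad,\quad\kappa\mapsto(0,\ 1,\ 1+\kappa,\ \dots,\ 1+\kappa+\dots+\kappa^{n-1})\,.\]
For $\kappa\ne1$ this configuration is equivalent to $(1,\kappa,\dots,\kappa^n)$.

\begin{prop}\label{pi1}
The homomorphism $f_{n*}\colon\pi_1(M_n)\to\pi_1(C_n)$ is injective.
\end{prop}
\begin{proof}
The map $f_2$ is an isomorphism. Let $n\ge3$ and assume the assertion for $n-1$. Then $f_{n-1}$ lifts to an injective map $\tilde f\colon\tilde M\to\mathcal T$ of universal covers. Let $D\subset\tilde M$ be the preimage of the primitive $n$-th roots of unity. Forgetting the first or the last point turns $f_n$ into $f_{n-1}$. Hence $\ker f_{n*}$ is contained in
\[\ker\bigl(\pi_1(M_n)\to\pi_1(M_{n-1})\bigr)=\pi_1(\tilde M\setminus D)\,,\]
which is free on loops $\ell_d$ around the points $d\in D$.

Let $C'\supset C_n$ be obtained by allowing $\zeta_0=\zeta_n$. Forgetting the last and the first point gives $C'=C_{n-1}\times_{C_{n-2}}C_{n-1}$. Let $E$ be the component of the preimage of $C'$ in $\mathcal T\times\mathcal T$ which contains the image of $(\tilde f,\tilde f)$. It is a fibre product of two copies of $\mathcal T$ over the universal cover of $C_{n-2}$, hence a contractible complex manifold.

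The divisor $\{\zeta_0=\zeta_n\}$ is the graph of the cyclic relabelling
\[\theta\colon C_{n-1}\to C_{n-1}\quad,\quad(\zeta_0,\dots,\zeta_{n-1})\mapsto(\zeta_1,\dots,\zeta_{n-1},\zeta_0)\,.\]
Its preimage in $E$ is a locally finite disjoint union of graphs of lifts $\tilde\theta\colon\mathcal T\to\mathcal T$. The complement $E^\circ$ of these graphs covers $C_n$. The group $\pi_1(E^\circ)$ lies in the kernel of $\pi_1(C_n)\to\pi_1(C_{n-1})$ and is therefore free. We have to show that $\pi_1(\tilde M\setminus D)\to\pi_1(E^\circ)$ is injective.

A point $d\in D$ is mapped to the graph of $\tilde\theta$ exactly if $\tilde\theta$ fixes $\tilde f(d)$. We now argue as in Thurston's rigidity theorem. The fixed points of $\theta$ are regular polygons, so there are finitely many, and the fixed set of $\tilde\theta$ is discrete. On the other hand, $\tilde\theta$ is a Teichm\"uller isometry, so it fixes the geodesic between any two fixed points. Thus it has at most one fixed point. As $\tilde f$ is injective, different points of $D$ are mapped to different graphs.

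Since $E$ is contractible, the linking number with each graph is a homomorphism $\pi_1(E^\circ)\to\Z$. On $\ell_d$ it is a local intersection multiplicity, which is positive for the graph belonging to $d$ and zero for all others. So any $m$ of the $\ell_d$ generate a subgroup of $\pi_1(E^\circ)$ whose abelianisation has rank $m$. This subgroup is free, hence free of rank $m$. Finitely generated free groups are Hopfian, so these $\ell_d$ satisfy no relation.
\end{proof}

\section{The cyclic quiver}\label{cyclic}
Consider the quiver with vertices $k\in\Z/(n+1)$ and arrows $b_k\colon k\to k+1$ and $a_k\colon k+1\to k$ for $0\le k\le n$. Let $U$ be the space of its representations of dimension $(1,\dots,1)$, with $0$ as the framing vertex. This GIT problem for $\T$ is the one studied by Donovan and Segal \cite{DS}. We equip it with the potential
\[W_U=a_0a_1\cdots a_n\,.\]
With $e_0=e_{n+1}=0$ and $w_k=e_{k+1}-e_k$, the coordinates $b_k$ and $a_k$ are sections of $\reg(w_k)$ and $\reg(-w_k)$. A point lies in $U^+$ if every vertex can be reached from $0$ along non-zero arrows, and in $U^-$ if $0$ can be reached from every vertex.

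Write $\delta=-\sum p_kw_k$ with $p_0,\dots,p_n\in\R$. Using that $\sum w_k=0$ is the only relation among the $w_k$, one sees that $\delta$ is generic if the $p_k$ are distinct in $\R/\Z$, and that the lattice points of $\delta+\nabla$ are then
\[\sum_k\lfloor t-p_k\rfloor w_k\quad,\quad t\in\R/\Z\setminus\{p_0,\dots,p_n\}\,.\]
So there is one for each of the $n+1$ arcs of this punctured circle. We label the arc containing $t$ by $m=\sum\lfloor t-p_k\rfloor\in\Z/(n+1)$ and call its weight $\chi_m$. If $p_k$ separates the arcs $m$ and $m+1$, then $\chi_{m+1}=\chi_m+w_k$.

The parameter $\delta=(s,\dots,s)$ corresponds to $p_k=ks$. In this way a closed curve $\gamma$ in $\C\setminus\Sigma$ based at $s_0$ also gives a closed path for $U$. We call a subspace $L\subset U$ \textit{oriented} if it is defined by $a_0=b_n=0$ and the vanishing of exactly one of $a_k,b_k$ for each $1\le k\le n-1$. The aim of this section is the following.

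\begin{prop}\label{detect}
If $\reg_L(\chi)\in\MF(U^+/\T,W_U)$ is $\gamma$-bounded for every oriented $L$ and every character $\chi$, then $\gamma$ is trivial in $\pi_1(M_n)$.
\end{prop}

Let $Q=\{a_0b_0=\dots=a_nb_n\}\subset U$ be the zero fibre of the moment map. The quotients $Q^\pm/\T$ are minimal resolutions of the $A_n$ singularity, so corollary \ref{res} applies. For every generic $\delta$, the endomorphism algebra of $\mathcal E_\delta|_Q$ is
\[\Pi=\C[\xi,\eta]\rtimes\Z/(n+1)\quad\text{with}\quad W_U=\xi^{n+1}\,.\]
Here $\xi$ and $\eta$ are the sums of the maps $a_k$ and $b_k$ between neighbouring line bundles. We use the grading in which $a_0$ has weight $1$, $b_0$ has weight $-1$, and the other coordinates have weight $0$. In the rest of this section we suppress shifts in isomorphisms of objects.

Let $S_m$ be the one-dimensional $\Pi$-module belonging to $\chi_m$, and $E_m$ its image in the window of $Q$. Since $W_U$ vanishes to order at least three, $\Hom^*(\bigoplus E_m,\bigoplus E_m)$ is the algebra $\wedge^*\C^2\rtimes\Z/(n+1)$ (see \cite{Dyc}). Thus the $E_m$ are $2$-spherical, and for $m\ne m'$ the space $\Hom^*(E_m,E_{m'})$ is one-dimensional if $m'=m\pm1$ and zero otherwise. We write
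\[T_m=\cone\bigl(\Hom^*(E_m,-)\otimes E_m\to\id\bigr)\]
for the spherical twists. For $P$ in the window, $\Hom^*(P,E_m)$ is computed by the complex $\Hom_\Pi(P,S_m)$. Hence
\begin{equation}\label{betti}
r(P)=\sum_m\dim\Hom^*(P,E_m)\,.
\end{equation}

\begin{lemma}\label{simples}
Under the assumption of proposition \ref{detect}, all $E_m$ are $\gamma$-bounded.
\end{lemma}
\begin{proof}
Let $f$ consist of the invariants $a_kb_k$, $\prod a_k$ and $\prod b_k$. At a point of $U^+$ with $f=0$ there is no cycle of non-zero arrows. As every vertex is reached from $0$, this forces $a_0=b_n=0$, so the point lies on an oriented subspace. A coherent sheaf supported on this locus has a finite filtration by sheaves on single oriented subspaces $L$, and these have finite resolutions by sums of the $\reg_L(\chi)$. Hence $P\otimes\Kos(f)$ is $\gamma$-bounded for every $P$ in the window of $U$. By lemma \ref{bounded}, so is $P$.

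Restriction to $Q$ commutes with transport and preserves $r$. Apply this to the factorisation $(a_k,W_U/a_k)$ with the terms $\reg(\chi_{m+1})$ and $\reg(\chi_m)$. Its restriction corresponds to the $m$-th indecomposable summand of $\Pi/\xi$. Finally, $S_m$ is the cokernel of the injective map $\eta$ between two of these summands.
\end{proof}

\begin{lemma}\label{cross}
Let the arc $m$ run from $p_k$ to $p_l$, and let $\delta'$ be obtained from $\delta$ by letting these two points pass each other. Let $\tau$ be the transport from $\delta$ to $\delta'$ with sign $\eps$, and let $E'_j$ be the objects belonging to $\delta'$. Then for all $j$
\[\tau^{-1}E'_j\cong T_m^{\pm1}E_j\,,\]
where the exponent is the sign of $\eps(l-k)$.
\end{lemma}
\begin{proof}
The only weight that changes is $\chi_m$, which is replaced by $\chi'_m=\chi_{m-1}+w_l$. Let $\eps(l-k)>0$. Then $\{b_k=a_l=0\}$ is disjoint from $U^\eps$. Indeed, for $k<l$ the vertices $k+1,\dots,l$ can only be entered through $b_k$ or $a_l$, and for $l<k$ the vertices $l+1,\dots,k$ can only be left through these arrows. So the Koszul complex
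\[0\to\reg(\chi'_m)\to\reg(\chi_{m-1})\oplus\reg(\chi_{m+1})\to\reg(\chi_m)\to0\]
is exact on $Q^\eps$. For a complex $F$ on $\{W_U=0\}\subset Q^\eps/\T$ and $F_\chi:=\RHom(\reg(\chi),F)$ we get the triangle
\[F_{\chi_m}\to F_{\chi_{m-1}}\oplus F_{\chi_{m+1}}\to F_{\chi'_m}\,.\]
Take for $F$ the complex corresponding to $S_j$. We read off that $\tau E_m\cong E'_m[1]$ and that $\tau E_j\cong E'_j$ for $j\ne m,m\pm1$. For $j=m\pm1$ we obtain a module of length two with submodule $S'_m$ and quotient $S'_j$, hence a triangle
\[E_m[-1]\to E_j\to\tau^{-1}E'_j\,.\]
Its first map is non-zero because $E'_j$ is indecomposable. So it is the evaluation map, and $\tau^{-1}E'_j\cong T_mE_j$. The case $\eps(l-k)<0$ follows by exchanging $\delta$ and $\delta'$.
\end{proof}

\begin{lemma}\label{E0}
We have $E_0\cong T_1\cdots T_{n-1}E_n$.
\end{lemma}
\begin{proof}
One summand of $\Pi/(\eta,\xi^{n+1})$ is uniserial with the factors $S_1,\dots,S_n,S_0$, read from the top. It is perfect over $\Pi/W_U$, since $\eta$ is not a zero divisor there. So it vanishes in the window, and $E_0$ is a shift of its quotient with the factors $S_1,\dots,S_n$. Let $N_k$ be the submodule of this quotient with the factors $S_k,\dots,S_n$. The space $\Hom^*(E_k,N_{k+1})=\Hom^*(E_k,E_{k+1})$ is spanned by the class of the extension $N_k$. Hence $N_k\cong T_kN_{k+1}$.
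\end{proof}

The last ingredient is the formula of Khovanov and Seidel \cite[Theorem 1.1]{KS}. It holds for every chain of spherical objects by the formality theorem of \cite[section 4]{ST}. Let $\mathfrak c_1,\dots,\mathfrak c_n$ be the standard chain of arcs in a disc with $n+1$ marked points, and let $I$ be the geometric intersection number, in which common end points count $\frac12$.

\begin{theorem}[\cite{KS,ST}]\label{KS}
For $n\ge2$, the twists along an $A_n$-chain $E_1,\dots,E_n$ of $2$-spherical objects in an enhanced triangulated category define an action $\beta\mapsto T_\beta$ of the braid group $B_{n+1}$, and
\[\dim\Hom^*(E_i,T_\beta E_j)=2\,I(\mathfrak c_i,\beta\mathfrak c_j)\,.\]
\end{theorem}

\begin{proof}[Proof of proposition \ref{detect}]
Subdividing a step into several steps of the same sign does not change the transport. So we may assume that in each step exactly two of the $p_k$ pass each other. Let $m_1,\dots,m_q$ be the labels of the arcs involved and $\nu_1,\dots,\nu_q$ the signs from lemma \ref{cross}. That lemma and the rule $T_{\Phi E}\Phi\cong\Phi T_E$ for equivalences $\Phi$ give
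\[\tau_\gamma^{-N}E_j\cong(T_{m_1}^{\nu_1}\cdots T_{m_q}^{\nu_q})^NE_j\,.\]
By lemma \ref{E0}, the right-hand side is $T_\beta^NE_j$, where $\beta\in B_{n+1}$ is obtained from the word $\sigma_{m_1}^{\nu_1}\cdots\sigma_{m_q}^{\nu_q}$ by the substitution
\begin{equation}\label{fill}
\sigma_0=(\sigma_1\cdots\sigma_{n-1})\,\sigma_n\,(\sigma_1\cdots\sigma_{n-1})^{-1}\,.
\end{equation}

The numbers $2\pi p_k$ are the arguments of the points $\kappa^k$, and on an arc of sign $\eps$ their moduli are ordered like the numbers $-\eps k$. Read $\sigma_m$ as the half twist along the $m$-th arc of the unit circle. Then our word is the diagram of the braid $(1,\kappa,\dots,\kappa^n)$ in $\C^*$, or of its mirror image under $\kappa\mapsto1/\bar\kappa$. In the two planes $\P^1\setminus\{\infty\}$ and $\P^1\setminus\{0\}$, the arc $0$ joins the ends of the chain of the other arcs along the one and along the other side. So (\ref{fill}) is the effect of filling in one of the two punctures of $\C^*$. Therefore $\beta$ is the pure braid $(1,\kappa,\dots,\kappa^n)$ in $\C$ along a loop $\gamma'$, which is the image of $\gamma$ under one of the homeomorphisms $\kappa\mapsto\kappa^{\pm1}$, $\kappa\mapsto\bar\kappa^{\pm1}$ of $M_n$.

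By lemma \ref{simples}, formula (\ref{betti}) and theorem \ref{KS}, the numbers
\[2\,I(\mathfrak c_i,\beta^N\mathfrak c_j)=\dim\Hom^*(\tau_\gamma^NE_i,E_j)\]
are bounded. The $\mathfrak c_i$ fill the marked disc, so only finitely many isotopy classes of arcs between marked points satisfy a given bound. Hence a positive power of $\beta$ fixes all $\mathfrak c_j$. It then commutes with $\sigma_1,\dots,\sigma_n$ and is central. Since $\pi_1(C_n)$ is torsion-free, $f_{n*}\gamma'=1$. We conclude by proposition \ref{pi1}.
\end{proof}

\section{Deforming the potential}\label{deform}
Set $d_k=k-\frac{n+1}2$ for $1\le k\le n$. On $\tilde V=V\oplus\C^2$, with invariant coordinates $c,\lambda$ on the second summand, we consider
\[\tilde W=\tr\bigl(z([x,y]-cy+uv)\bigr)+\lambda\,v(x-cd_1)(x-cd_n)u\,.\]
It has weight one if $\C^*$ scales $z$ and $\lambda$. For fixed $c,\lambda\ne0$ we define the $\T$-equivariant map
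\[\iota\colon V':=\{(y,z,u,v)\mid\tr y=\tr z=0\}\to\tilde V\quad,\quad x=c\cdot\diag(d_1,\dots,d_n)\,,\]
and set $W'=\iota^*\tilde W$. The $\T$-representation $V'$ has the same polytope $\nabla$ as the $\GL_n$-representations $V$ and $\tilde V$. The $x$-invariant subspaces of $\C^n$ are the coordinate subspaces, so $\iota^{-1}(\tilde V^\pm)=V'^\pm$. Hence $\iota^*$ commutes with transport. On $\tilde V$ and $V'$ we use the parameters $\delta(s)$.

For $\pi\in\sym_n$ let $\mathfrak n_\pi$ be the conjugate by $\pi$ of the space $\mathfrak n$ of strictly upper triangular matrices, and let
\[L_\pi:=\{y,z\in\mathfrak n_\pi,\ v=0\}\subset V'\,.\]

\begin{lemma}\label{coords}
There is a $\T$-equivariant polynomial isomorphism $V'\cong U\times J\times J^\vee$, fixing the origin, under which $W'$ is the sum of $W_U$ and the pairing of the representation $J$ with its dual. Each $L_\pi$ becomes the product of an oriented subspace and a coordinate subspace of $J\times J^\vee$ on which at least one coordinate of every dual pair vanishes. Every oriented subspace occurs.
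\end{lemma}
\begin{proof}
Put $g_k=\lambda c^2(k-1)(k-n)$, which vanishes exactly for $k=1,n$. Then
\[W'=\sum_{k,l}z_{kl}\bigl(c(l-k-1)y_{lk}+u_lv_k\bigr)+\sum_{k=2}^{n-1}g_ku_kv_k\,.\]
For $l\ne k+1$ we replace $y_{lk}$ by the bracket $y'_{lk}$, taking the traceless part on the diagonal. This splits off the terms $z_{kl}y'_{lk}$. We set
\[a_k=z_{k,k+1},\quad b_k=y_{k+1,k}\quad(1\le k\le n-1),\qquad a_0=v_1,\quad b_0=u_1,\quad a_n=u_n,\quad b_n=v_n\,.\]
What remains of $W'$ is
\[a_0a_1u_2+\sum_{k=2}^{n-1}v_ku'_k\quad\text{with}\quad u'_k:=g_ku_k+a_ku_{k+1}\,.\]
The substitution $u_k\mapsto u'_k$ is triangular. Solving it gives $u_2=C\,a_2\cdots a_n+\sum_{k=2}^{n-1}h_ku'_k$ with a constant $C\ne0$ and polynomials $h_k$ in $a_2,\dots,a_{n-1}$. With $v'_k:=v_k+a_0a_1h_k$ the remaining terms become
\[C\,a_0\cdots a_n+\sum_{k=2}^{n-1}v'_ku'_k\,,\]
and we absorb $C$ into $a_0$. All substitutions are invertible and equivariant.

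The condition $v=0$ is equivalent to $a_0=b_n=0$ and $v'=0$. Where it holds, $y'_{lk}$ is a non-zero multiple of $y_{lk}$. For $k\ne l$, exactly one of the entries $(k,l)$ and $(l,k)$ vanishes on $\mathfrak n_\pi$, and the diagonal vanishes too. This gives the description of $L_\pi$. Every orientation of the chain $1,\dots,n$ is induced by a total order, which proves the last assertion.
\end{proof}

The next lemma is an instance of the compatibility of windows with Kn\"orrer periodicity (compare \cite{PT}).

\begin{lemma}\label{knoerrer}
Let $\gamma$ be a closed curve in $\C\setminus\Sigma$. If all $\reg_{L_\pi}(\chi)\in\MF(V'^+/\T,W')$ are $\gamma$-bounded, then the assumption of proposition \ref{detect} holds.
\end{lemma}
\begin{proof}
Among the pairs of weights of $V'$, each $\pm(e_k-e_l)$ occurs twice and each $\pm e_k$ once. The pairs of $U$ are the $\pm w_k$, and $\sum w_k=0$. Hence $\det J\equiv(1,\dots,1)$ modulo $2$. We can therefore twist the Koszul factorisation of the pairing on $J\times J^\vee$ by a character so that its weights are centred at $-(\frac12,\dots,\frac12)$. Call the result $\mathcal K$.

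The polytope of $V'$ is the sum of those of $U$ and of $J\times J^\vee$. So $P\mapsto P\boxtimes\mathcal K$ maps the window of $U$ at $(s,\dots,s)$ to the window of $V'$ at $\delta(s)$. It descends to the semistable quotients, because $U^\pm\times J\times J^\vee$ is an open neighbourhood of the critical locus in $V'^\pm$. It multiplies $r$ by $2^{\dim J}$. Thus $P$ is $\gamma$-bounded if $P\boxtimes\mathcal K$ is.

For a dual pair of coordinates $p,q$ with potential $pq$, the structure sheaves of $\{p=0\}$ and $\{q=0\}$ both give the Koszul factorisation, and that of the origin gives two copies of it, up to shifts and characters. By lemma \ref{coords}, each $\reg_L(\chi)\boxtimes\mathcal K$ with $L$ oriented is therefore a summand of a shift of some $\reg_{L_\pi}(\chi')$.
\end{proof}

\begin{lemma}\label{lift}
For every character $\chi$ of $\T$ there is an object $P_\chi$ in the graded window of $(\tilde V,\tilde W)$ at $\delta(s_0)$ such that, for all $c,\lambda\ne0$,
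\[\iota^*P_\chi\cong\bigoplus_{\pi\in\sym_n}\reg_{L_\pi}(\pi\chi)\quad\text{in}\quad\MF(V'^+/\T,W')\,.\]
\end{lemma}
\begin{proof}
Let $\mathbb B\subset\GL_n$ be the group of upper triangular matrices and $\mathfrak b$ its Lie algebra. The subspace
\[\tilde L=\{x\in\mathfrak b,\ y\in\mathfrak n,\ z\in\mathfrak n\oplus\C\cdot\id,\ v=0\}\subset\tilde V\]
is invariant under $\mathbb B\times\C^*$, and $\tilde W$ vanishes on it. Push the line bundle $\reg(\chi)$ forward along the proper map $\GL_n\times_{\mathbb B}\tilde L\to\tilde W^{-1}(0)$, restrict it to $\tilde V^+$, and let $P_\chi$ be the corresponding object of the window.

Consider the slice of $\tilde V$ on which $x$ is diagonal with distinct eigenvalues. Its map to $[\tilde V/\GL_n]$ is smooth, so push-forward commutes with restriction to it. The Grothendieck--Springer map is \'etale over such an $x$, with fibre the $n!$ coordinate flags. Hence our sheaf restricts to the sum of the $\reg(\pi\chi)$ on the intersections of the slice with the $\pi\tilde L$. The slice is the product of $V'$ and the space with coordinates $(x,\tr z,c,\lambda)$, and each intersection is the product of $L_\pi$ and this second factor. The formula for the derived pull-back follows.
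\end{proof}

\begin{proof}[Proof of theorem \ref{local}]
Assume first that $\gamma$ lifts to a closed curve in $\C\setminus\Sigma$. Let $f$ consist of the functions $\tr(x^ay^b)$ with $1\le a+b\le n$, which cut out $\mu^{-1}(0)\subset H$. For $P$ in the graded window of $V$, the object $P\otimes\Kos(f)$ is mapped by $\tau_\gamma$ to a shift of itself. So $P$ is $\gamma$-bounded by lemma \ref{bounded}. Restriction from $\tilde V$ to $V=\{c=\lambda=0\}$ commutes with transport and preserves $r$. Hence all $P_\chi$ are $\gamma$-bounded.

The point $\iota(0)\in\tilde W^{-1}(0)$ depends linearly on $(c,\lambda)$. The dimension of the cohomology of the fibre of a factorisation is upper semicontinuous on $\tilde W^{-1}(0)$. Thus, for each $\chi$ and $N$, the inequality
\[r(\tau_\gamma^N\iota^*P_\chi)=r(\iota^*\tau_\gamma^NP_\chi)\le r(\tau_\gamma^NP_\chi)\]
holds for $(c,\lambda)$ in a non-empty Zariski open set. Choose $(c,\lambda)$ in the intersection of these countably many sets. Then all $\iota^*P_\chi$ are $\gamma$-bounded. By lemma \ref{lift}, lemma \ref{knoerrer} and proposition \ref{detect}, $\gamma$ is trivial in $\pi_1(M_n)$.

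In general, $\rho$ preserves the objects supported on $\mu^{-1}(0)$, being linear over the $\tr(x^ay^b)$. So the elements satisfying the assumption of the theorem form a normal subgroup. It contains all commutators $[\gamma,\gamma']$, and these lift to closed curves. Hence the image of $\gamma$ is central in $\pi_1(M_n)$. This group is free of rank at least two, so its centre is trivial.
\end{proof}

\section{Hilbert schemes of arbitrary surfaces}\label{global}
Let $Y\to B$ be a projective resolution of a variety. We denote by $\mathcal G(B)$ the group of isomorphism classes of kernels in $\D^b(Y\times Y)$ which are set-theoretically supported on $Y\times_BY$ and have an inverse of the same kind.

\begin{lemma}\label{kernel}
The action $\rho$ is induced by a homomorphism to $\mathcal G(S)$.
\end{lemma}
\begin{proof}
All functors in its definition lift to dg enhancements. By \cite{Toe} they are given by quasi-coherent kernels, compatibly with composition. By \cite{BKR,Hai}, the variety $H$ has a tilting bundle with endomorphism algebra $\C[\A^{2n-2}]\rtimes\sym_n$. A kernel of an equivalence corresponds to a complex of bimodules over this algebra which is perfect on one side, so it is bounded and coherent. By linearity over the $\tr(x^ay^b)$, the image of a skyscraper sheaf is supported on the same fibre of $\mu$. This gives the condition on the support.
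\end{proof}

Let $h\colon B'\to B$ be an \'etale map of varieties and $Y'=Y\times_BB'$. Then $Y'\times_{B'}Y'$ is open and closed in $Y'\times_BY'$. For $K\in\mathcal G(B)$ let $h^\sharp K$ be the summand of $(h\times h)^*K$ supported there. The \'etale map $1\times h$ identifies $Y'\times_{B'}Y'$ with $Y'\times_BY$. So $h^\sharp K$ is the unique kernel with this support satisfying
\[(1\times h)_*h^\sharp K\cong(h\times1)^*K\,.\]
This relation says that $h_*$ intertwines the two kernels. Consequently $h^\sharp\colon\mathcal G(B)\to\mathcal G(B')$ is a homomorphism, and $h^\sharp K$ acts on the objects supported over a point $\sigma$ as $K$ acts on those supported over $h(\sigma)$.

Let now $Y=X^{[n]}$ and $B=S^nX$. A morphism $\phi$ from an open subset of $X$ to $\A^2$ is a \textit{chart} at $\sigma\in B$ if it is \'etale at, and injective on, the support of $\sigma$. Charts exist at every point. The set $B_\phi$ of points at which $\phi$ is a chart is open, the induced map
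\[h_\phi\colon B_\phi\to S^n\A^2=\A^2\times S\]
is \'etale, and the part of $Y$ over $B_\phi$ is the pull-back of $\A^2\times H$. For $K\in\mathcal G(S)$ we set $K_\phi:=h_\phi^\sharp(\reg_\Delta\boxtimes K)$.

\begin{lemma}\label{indep}
If $\phi_0$ and $\phi_1$ are charts at $\sigma$, then $K_{\phi_0}\cong K_{\phi_1}$ over a neighbourhood of $\sigma$.
\end{lemma}
\begin{proof}
Put $\phi_t=(1-t)\phi_0+t\phi_1$. By symmetry it suffices to show that $K_{\phi_t}\cong K_{\phi_0}$ near $\sigma$ for all but finitely many $t$. Let $\Omega\subset B_{\phi_0}\times\A^1$ be the open set on which $\phi_t$ is a chart, with resolution $\nu\colon Y_\Omega\to\Omega$. Performing the above construction relative to $\A^1$ gives a complex $\mathcal P$ on $Y_\Omega\times_{\A^1}Y_\Omega$ whose restriction to the fibre over $t$ is the convolution of $K_{\phi_0}^{-1}$ and $K_{\phi_t}$. For $t=0$ this is $\reg_\Delta$.

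The support of $\mathcal P$ is proper over the first factor. Hence the set of points of $Y_\Omega$ over which the derived fibre of $\mathcal P$ is a sheaf of length one is open. It contains the preimage of a neighbourhood of $(\sigma,0)$. There $\mathcal P$ is a line bundle $\mathcal L$ on the graph of a morphism (see \cite[Corollaries 5.23 and 6.14]{Huy}). The morphism commutes with the birational map $\nu$, so it is the identity.

The restriction of $\mathcal L$ to $t=0$ is trivial and has no higher direct images, as $B$ has rational singularities. So $t$ acts surjectively on $R^1\nu_*\mathcal L$, and this sheaf vanishes near $(\sigma,0)$. Thus the trivialising section extends, and $\mathcal L$ is trivial over a neighbourhood of $(\sigma,0)$.
\end{proof}

Let $S^\circ\subset S$ and $B^\circ\subset B$ be the loci of reduced cycles, over which the resolutions are isomorphisms. Over $S^\circ$, a kernel $K\in\mathcal G(S)$ is invertible and supported on the diagonal. So it is a shifted line bundle on the diagonal (see \cite[Lemma 4.5 and Corollary 5.23]{Huy}). Now $S^\circ$ is the free quotient by $\sym_n$ of an open subset of $\A^{2n-2}$ with complement of codimension two. Hence this line bundle comes from a character of $\sym_n$. The same character and shift define a kernel $K^\circ$ over $B^\circ$, whose restrictions are isomorphic to those of the $K_\phi$.

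\begin{prop}\label{glue}
For $K\in\mathcal G(S)$ there is a unique $K_B\in\mathcal G(B)$ which is locally on $B$ isomorphic to the $K_\phi$ and which is isomorphic to $K^\circ$ over $B^\circ$. The map $K\mapsto K_B$ is a homomorphism.
\end{prop}
\begin{proof}
Over any open $\Omega\subset B$ an invertible kernel has the same self-extensions as $\reg_\Delta$. So the negative ones vanish, and its automorphism group is
\[\reg(\Omega)^*=\reg(\Omega\cap B^\circ)^*\,,\]
because $B$ is normal and $B\setminus B^\circ$ has codimension two. Fix identifications of the $K_\phi$ with $K^\circ$ over $B_\phi\cap B^\circ$. Each local isomorphism of lemma \ref{indep} can be rescaled in exactly one way so that it respects them. The rescaled isomorphisms satisfy the cocycle condition by uniqueness.

As the negative extensions vanish, morphisms and objects glue along a finite open cover of $B$ (Mayer--Vietoris, as in \cite[3.2]{BBD}). We get a complex on a neighbourhood of $Y\times_BY$, which we extend by zero. The same argument proves uniqueness. The two characterising properties are compatible with convolution. This shows that $K\mapsto K_B$ is multiplicative, and in particular that $K_B$ is invertible.
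\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Lemma \ref{kernel} and proposition \ref{glue} give a homomorphism $\rho_X\colon\pi_1(M_n)\to\Aut(\D^b(X^{[n]}))$. An automorphism $g$ of $X$ acts by $g^{[n]}_*$. A line bundle $L$ on $X$ acts by the tensor product with the pull-back $\mathcal D_L$ of the descent of $L^{\boxtimes n}$ to $B$. Conjugation by these functors preserves the two properties in proposition \ref{glue}, since $g$ permutes the charts and $\mathcal D_L$ is locally trivial over $B$. So they commute with $\rho_X$.

Suppose that $\rho_X(\gamma)\circ[k]\circ g^{[n]}_*\circ(-\otimes\mathcal D_L)\cong\id$. Looking at the supports of the images of general skyscraper sheaves gives $g=\id$. Then $\rho_X(\gamma)$ acts as a shift on the objects supported over a point $n\cdot p\in S^nX$. Applying this in a chart to the objects $\reg_{\phi(p)}\boxtimes F$, with $F$ supported on $\mu^{-1}(0)$, we find that $\gamma$ satisfies the assumption of theorem \ref{local}. So $\gamma=1$. It follows that $k=0$ and that $\mathcal D_L$, hence $L$, is trivial.
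\end{proof}

\section{Generalised Kummer varieties}
Let $A$ be an abelian surface and $N_{n-1}A\subset A^n$ the kernel of the summation map. The generalised Kummer variety $K_{n-1}A\subset A^{[n]}$ is the preimage of $B:=N_{n-1}A/\sym_n\subset S^nA$.

\begin{theorem}
For every $n\ge2$ there is an injective homomorphism
\[\pi_1(M_n)\times\Z\hookrightarrow\Aut(\D^b(K_{n-1}A))\,,\]
where $\Z$ acts by shifts and $\pi_1(M_n)$ acts \'etale locally over $B$ through $\rho$.
\end{theorem}
\begin{proof}
Let $\phi$ be a chart of $A$ at $\sigma\in B$. Composing with the projection $S^n\A^2\to S$ gives a map $h_\phi$ from a neighbourhood of $\sigma$ in $B$ to $S$, under which $H$ pulls back to $K_{n-1}A$. We now add to the definition of a chart the open condition that $h_\phi$ be \'etale at $\sigma$.

Such charts exist. Choose $\phi$ injective on the support of $\sigma$ and such that its differential at each point of the support is the same isomorphism $T_0A\cong\C^2$. The induced map $N_{n-1}A\dashrightarrow\A^{2n-2}$ is then \'etale and preserves stabilisers at the points over $\sigma$. So it induces an \'etale map of the quotients.

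With $K_\phi:=h_\phi^\sharp K$, the proofs of lemma \ref{indep} and proposition \ref{glue} apply without change and give the action. The point $n\cdot0\in B$ is mapped by every chart to $0\in S$. Hence an element of $\pi_1(M_n)$ which acts by a shift is trivial by theorem \ref{local}.
\end{proof}

\end{document}
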